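\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Greatest common divisors in isogeny classes and at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be a subvariety of codimension at least two of the moduli space of principally polarized abelian varieties. We show that, as a point varies in an $S$-isogeny class, its congruences with $W$ account for a negligible part of its Faltings height, outside finitely many weakly special subvarieties. This is a modular counterpart of the theorems of Corvaja--Zannier and Levin on greatest common divisors at $S$-units. The same estimate holds for the CM points that are not supersingular at a given prime.
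\end{abstract}

\section{Introduction}

This paper is about congruences between an abelian variety defined over a number field and a fixed subvariety of the moduli space. We fix an integer $g\ge2$ and set $n=g(g+1)/2$. We write $\mathcal A_g$ for the coarse moduli scheme over $\Z$ of principally polarized abelian varieties of dimension $g$, and $A_g$ for its generic fibre. For $y\in A_g(\Qb)$ we let $A_y$ be the corresponding abelian variety and $h(y)$ be its stable Faltings height. The quantity we want to bound is the following.

\begin{definition}\label{def_gcd}
Let $W$ be a closed subscheme of $A_g$, with schematic closure $\mathcal W$ in $\mathcal A_g$. Let $L$ be a number field and let $y\in A_g(L)$ be a point outside $W$. Call a finite place $v$ of $L$ \textbf{good} if $A_y$ has potentially good reduction at $v$. At a good place $y$ extends to an $\mathcal O_v$-point of $\mathcal A_g$, and we let $i_v(y,W)$ be the length of the pullback of $\mathcal W$ along this point. We set
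\[
\gamma_W(y)=\frac1{[L:\Q]}\sum_{v\text{ good}}i_v(y,W)\log Nv .
\]
\end{definition}

This number does not depend on $L$. If $W$ is cut out by two Siegel modular forms, then $\gamma_W(y)$ measures the greatest common divisor of their values at $y$. There is no loss in taking $W$ to be defined over $\Q$, since a subvariety can be replaced by the union of its conjugates.

The product formula gives $\gamma_W(y)\ll\max\{1,h(y)\}$. If $W$ has codimension at least two, a congruence between $y$ and $W$ is an unlikely intersection in $\mathcal A_g$, and one expects much more to be true. The model is the multiplicative group. By theorems of Bugeaud, Corvaja and Zannier \cite{BCZ,CZ} and of Levin \cite{Lev}, the logarithmic gcd of two coprime polynomials at a point with $S$-unit coordinates is at most $\varepsilon$ times the height of the point, outside finitely many translates of proper subgroups. In the usual dictionary between tori and Shimura varieties, groups of $S$-units correspond to $S$-isogeny classes, and translates of subgroups correspond to weakly special subvarieties. Our aim is to prove the resulting statement for $A_g$.

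The proofs for tori rest on the subspace theorem, which applies to points over a fixed number field. They cannot be transposed, because an isogeny class has only finitely many points over any given number field. We shall use instead the fact that the Galois orbits are large.

\subsection{Notation and statement of the results}

An isogeny $\phi:A\to B$ of principally polarized abelian varieties has \textbf{multiplier} $N$ if it pulls back the polarization of $B$ to $N$ times that of $A$. It is \textbf{primitive} if it is not divisible by any integer larger than 1. For a finite set of primes $S$, the \textbf{$S$-isogeny class} of $A$ is the set of points of $A_g(\Qb)$ that receive an isogeny from $A$ whose multiplier is a product of primes in $S$. We call $A$ \textbf{Hodge generic} if its Mumford--Tate group is $\operatorname{GSp}_{2g}$.

In the three theorems that follow, $W$ is a closed subscheme of $A_g$ of codimension at least two, and $\varepsilon$ is a positive real number.

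\begin{theorem}\label{thm_S}
Let $A/\Qb$ be a principally polarized abelian variety of dimension $g$ and let $S$ be a finite set of primes. There exist a constant $C$ and a finite union $Z$ of proper weakly special subvarieties of $A_g$ such that every point $y\notin Z$ of the $S$-isogeny class of $A$ lies outside $W$ and satisfies
\begin{equation}\label{eq_main}
\gamma_W(y)\le\varepsilon h(y)+C .
\end{equation}
If $A$ is Hodge generic, then $Z$ can be taken to be finite.
\end{theorem}

No hypothesis is made on the endomorphisms of $A$, and the Mumford--Tate conjecture is not assumed. For Hodge generic $A$ we can also treat almost all multipliers:

\begin{theorem}\label{thm_density}
Suppose that $A$ is Hodge generic. Let $\mathcal E$ be the set of integers $N$ for which there is a primitive isogeny $A\to A_y$ of multiplier $N$ with $y\notin W$ and $\gamma_W(y)>\varepsilon\log N$. Then $\mathcal E$ has natural density zero.
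\end{theorem}

For CM points the isogeny class may vary:

\begin{theorem}\label{thm_CM}
Let $\ell$ be a prime. Let $\Sigma_\ell$ be the set of CM points $y\in A_g(\Qb)$ such that the reduction of $A_y$ at some place above $\ell$ is not supersingular. There exist a constant $C$ and a finite union $Z$ of proper special subvarieties of $A_g$ such that every $y\in\Sigma_\ell\setminus Z$ lies outside $W$ and satisfies \eqref{eq_main}.
\end{theorem}

The products of polarized abelian varieties form a locus of codimension two in $A_3$, and this leads to an application to curves. Let $Y$ be a curve of genus 3 with semistable reduction over $L$. Let $\delta_v$ be the number of singular points on the geometric fibre at $v$ of its minimal regular model. Set $\Delta(Y)=[L:\Q]^{-1}\sum_v\delta_v\log Nv$, the sum being over the places where $\operatorname{Jac}Y$ has good reduction. When $\operatorname{Jac}Y$ has complex multiplication, this is the whole stable discriminant.

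\begin{corollary}\label{cor_curves}
For every $\varepsilon>0$, the quantity $\Delta(Y)-\varepsilon h(\operatorname{Jac}Y)$ is bounded above on each of the following sets of curves of genus 3:
\begin{enumerate}
\item the curves whose Jacobian lies in the $S$-isogeny class of a fixed threefold $A$ with $\operatorname{End}_{\Qb}(A)=\Z$;
\item the curves whose Jacobian lies in $\Sigma_\ell$, outside a finite union of proper special subvarieties depending on $\ell$ and $\varepsilon$.
\end{enumerate}
\end{corollary}

\begin{remark}
It is natural to expect \eqref{eq_main} on a full isogeny class, and on the set of all CM points. We do not prove this: the method says nothing about isogenies of large prime multiplier. Nor does it make $C$ or $Z$ effective.
\end{remark}

Let us compare these statements with earlier work. Silverman \cite{Sil05} interpreted greatest common divisors as heights relative to subschemes of codimension at least two, and related them to Vojta's conjecture. In the modular setting, Campagna and Dill \cite{CD} studied the gcd of two values of a Hilbert class polynomial. That is a gcd of norms rather than the norm of a gcd, and our theorems do not bound it. For special \emph{divisors}, Charles \cite{Cha} and Shankar, Shankar, Tang and Tayou \cite{SSTT} proved results in the opposite direction, producing infinitely many congruences. In the same vein, Habegger and Pazuki \cite{HP} showed that a genus 2 curve with CM by the maximal order of a quartic field, the real quadratic subfield being fixed, has bad reduction somewhere once its height is large. In genus 3, the size of the primes of bad reduction of a CM curve is bounded in \cite{KLL}. We know of no previous estimate of the form \eqref{eq_main} on $A_g$.

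Two of our ingredients are borrowed. Bounding a gcd by means of a section with high vanishing order is an idea of Garc\'ia-Fritz and Pasten \cite{GFP}; for gcd estimates along orbits of self-maps see Matsuzawa \cite{Mat}. Realizing Galois conjugates as Hecke translates is the basis of the work of Edixhoven and Yafaev \cite{EY}, and was applied to $S$-Hecke orbits by Orr \cite{Orr}.

We end with an outline of the proof. Suppose that $\gamma_W(y)\ge\varepsilon h(y)$, and that $r$ fixed Hecke translates of $y$ are Galois conjugates of $y$. Then $y$ has equally large congruences with $r$ translates of $W$. If these translates overlap little, their total contribution is about $r\varepsilon h(y)$. On the other hand, as $W$ has codimension at least two, there is a modular form of weight $O(t\sqrt r)$ that vanishes to order $t$ on all of them. The total contribution is therefore $O(\sqrt r\,h(y))$, which is absurd for large $r$. Section \ref{sec_criterion} makes this argument precise. The required Galois conjugates are found in section \ref{sec_isogeny} for isogeny classes and in section \ref{sec_CM} for CM points. Section \ref{sec_curves} treats curves of genus 3.

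\section{Preliminaries}

We recall here some standard facts on Siegel modular varieties and on heights. Unless otherwise stated, schemes, subschemes and irreducible components are taken over $\Q$.

\subsection{The Siegel tower}

We refer to \cite{Del,FC} for this paragraph. Let $G=\operatorname{GSp}_{2g}$. For a compact open subgroup $U$ of $G(\Af)$ let $\Sh_U$ be the Siegel modular variety of level $U$, so that $\Sh_{G(\widehat\Z)}=A_g$. Each $\Sh_U$ is irreducible of dimension $n$, because $\Gal(\Qb/\Q)$ permutes its geometric components transitively. A geometric point of $\Sh=\varprojlim\Sh_U$ is a polarized abelian variety $B$ up to isogeny, together with a symplectic similitude $\eta$ from $\Af^{2g}$ to the adelic Tate module of $B$. The group $G(\Af)$ acts on the right, and its action commutes with that of Galois.

Let $U_0$ be the principal congruence subgroup of level 3, and call $U$ \textbf{small} if it is contained in a conjugate of $U_0$. For small $U$ the variety $\Sh_U$ is smooth. For $U'\subseteq U$ the map $\Sh_{U'}\to\Sh_U$ is finite \'etale, and its geometric fibres are copies of $U/U'$.

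The Hodge line bundle $\omega$ extends to an ample line bundle on the minimal compactification $X_U$. Since $g\ge2$, the Koecher principle gives $H^0(\Sh_U,\omega^k)=H^0(X_U,\omega^k)$. The transition maps and the isomorphisms $\Sh_{aUa^{-1}}\to\Sh_U$, $y\mapsto ya$, extend to finite maps of the compactifications, and they preserve $\omega$. For a subscheme $Y$ of $\Sh_U$ we write
\[
Y^a=\{y:ya\in Y\}\subseteq\Sh_{aUa^{-1}}.
\]
If $Y$ is closed, reduced and of pure dimension $d$, we set
\[
\deg Y=(\omega^d\cdot\overline Y),\qquad\delta(Y)=\frac{\deg Y}{\deg\Sh_U}.
\]
The number $\delta(Y)$ does not change if we replace $Y$ by $Y^a$ or by its pullback to a smaller level. We usually denote such a pullback by the same letter.

\subsection{Equidistribution of Hecke points}

For $a\in G(\Af)$ let $\deg(a)$ be the cardinality of $G(\widehat\Z)aG(\widehat\Z)/G(\widehat\Z)$. We have $\deg(aa')\le\deg(a)\deg(a')$. If $a\in G(\Q_\ell)$, and $\|\cdot\|$ is the maximum of the absolute values of the entries, then
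\begin{equation}\label{eq_deg}
\deg(a)\ge\|a\|\,\|a^{-1}\|.
\end{equation}
Indeed, by the Cartan decomposition we may assume that $a$ is diagonal. A suitable long root subgroup of $G(\Z_\ell)$ then meets $aG(\Z_\ell)a^{-1}$ in a subgroup of index $\|a\|\,\|a^{-1}\|$.

\begin{theorem}[{\cite{COU}, \cite[Theorem 1.2]{EO}}]\label{thm_equi}
Fix $z\in\Sh(\C)$. As $\deg(a)\to\infty$, the image of the Haar probability measure of $G(\widehat\Z)$ under the map $u\mapsto zua\in A_g(\C)$ converges weakly to the invariant probability measure on $A_g(\C)$.
\end{theorem}

In particular, the mass that these measures give to a proper Zariski closed subset tends to zero.

\subsection{Heights}

Let $h_\omega$ be a Weil height on $X_U$ attached to $\omega$. As a function on $\Sh(\Qb)$, it is independent of $U$ up to a bounded function. By \cite[\S3]{Fal}, it differs from the Faltings height of the image in $A_g$ by $O(\log(2+|h_\omega|))$. Thus $h$ is bounded below, and $h_\omega/h\to1$ whenever either height tends to infinity.

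We use the local heights of closed subschemes of \cite[\S2]{Sil87}. Let $I$ be a nonzero ideal sheaf on $X_U$, and let $F_1,\dots,F_m$ be global sections generating $I\otimes\omega^k$. Fix an adelic metric on $\omega$. For a point $y$ outside the zero locus of $I$ one sets
\[
\lambda_I(y,v)=\max\Bigl\{0,\,-\log\max_j\|F_j(y)\|_v\Bigr\}.
\]
Sums over the places of a field of definition $L$ of $y$ are taken with the weights $[L_v:\Q_v]/[L:\Q]$. Up to errors whose sum over $v$ is bounded independently of $y$, the function $\lambda_I$ depends only on $I$, is compatible with pullback, and satisfies $\lambda_{IJ}=\lambda_I+\lambda_J$ and $\lambda_{I+J}=\min\{\lambda_I,\lambda_J\}$. We set
\[
\gamma_I(y)=\sum_{v\text{ good}}\lambda_I(y,v).
\]

The scheme $\mathcal A_g$ is open in its minimal compactification, which is projective over $\Z$ \cite[Chapter V]{FC}, and at a good place $y$ does not reduce to the boundary. It follows that $\gamma_\partial$ is bounded, where $\partial$ is the ideal of the boundary of $X_U$. If two ideals $I,I'$ agree on $\Sh_U$, then $\partial^mI\subseteq I'$ and $\partial^mI'\subseteq I$ for some $m$. Hence, up to $O(1)$, the function $\gamma_I$ depends only on the restriction of $I$ to $\Sh_U$. For the pullback of the ideal of a subscheme $W$ of $A_g$ we recover definition \ref{def_gcd}, again up to $O(1)$.

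\begin{lemma}\label{lem_heights}
Let $I,J,I_1,\dots,I_r$ be nonzero ideal sheaves on $\Sh_U$. Outside their zero loci, the following hold up to $O(1)$.
\begin{enumerate}
\item $\gamma_{IJ}=\gamma_I+\gamma_J$, and $\gamma_J\le\gamma_I$ if $I\subseteq J$.
\item $\sum_j\gamma_{I_j}\le\gamma_{I_1\cap\dots\cap I_r}+\sum_{j<j'}\gamma_{I_j+I_{j'}}$.
\item $\gamma_I$ is Galois invariant, and it is compatible with pullback by transition maps and by Hecke translations.
\item If $I$ is the ideal of the divisor of a nonzero $F\in H^0(X_U,\omega^k)$, then $\gamma_I\le kh_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds place by place. So does (2), because nonnegative real numbers satisfy $\sum_jx_j\le\max_jx_j+\sum_{j<j'}\min\{x_j,x_{j'}\}$. For (3), note that $I$ is defined over $\Q$ and that isogenous varieties have the same good places. In (4), the sum over all places is $kh_\omega+O(1)$ and its terms are nonnegative.
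\end{proof}

\section{A criterion for the gcd to be negligible}\label{sec_criterion}

In this section we fix a sequence $(y_i)$ in $\Sh(\Qb)$ with $h(y_i)\to\infty$. We assume that it is \textbf{generic}, meaning that every proper closed subset of $A_g$ contains the image of $y_i$ for only finitely many $i$. The same then holds at every level. We also fix a nonprincipal ultrafilter on the set of indices. Limits in $i$ are taken along it, and ``for most $i$'' means for a set of indices belonging to it.

For a proper closed subscheme $Y$ of $\Sh_U$, with ideal $I$, set
\[
\mu(Y)=\mu(I)=\lim_i\frac{\gamma_I(y_i)}{h(y_i)}.
\]
This number is nonnegative. It is finite by parts (1) and (4) of lemma \ref{lem_heights}, and it does not change under pullback to a smaller level. The relations (1) and (2) hold for $\mu$ with no error term, and (4) becomes $\mu(I)\le k$.

\begin{definition}
An element $a\in G(\Af)$ is a \textbf{symmetry} of $(y_i)$ if, for every $U$, the images of $y_ia$ and $y_i$ in $\Sh_U$ are conjugate under $\Gal(\Qb/\Q)$ for most $i$.
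\end{definition}

If $y_ia_i$ is conjugate to $y_i$ for most $i$, and $a_i\to a$, then $a$ is a symmetry. By lemma \ref{lem_heights}(3), every symmetry satisfies
\begin{equation}\label{eq_inv}
\mu(Y^a)=\mu(Y).
\end{equation}

\subsection{An auxiliary modular form}

It is essential that the constant in the next lemma does not depend on the level.

\begin{lemma}\label{lem_form}
There is a constant $c_g$ with the following property. Let $U\subseteq U_0$, and let $Y\subset\Sh_U$ be closed and reduced, of pure dimension $d<n$. Let $\kappa$ be a rational number with
\[
\kappa>c_g\max\bigl\{\delta(Y)^{1/(n-d)},\,\delta(Y)^{1/n}\bigr\}.
\]
Then, for some integer $t>0$ with $\kappa t\in\Z$, there is a nonzero $F\in H^0(X_U,\omega^{\kappa t})$ that vanishes to order at least $t$ at every generic point of $Y$.
\end{lemma}

\begin{proof}
Let $P_U\to\Sh_U$ be the $\mathbb G_m$-torsor whose ring of regular functions is $\bigoplus_kH^0(\Sh_U,\omega^k)$. It is smooth, and it is quasi-affine because $\omega$ is ample. The tangent bundle of $P_{U_0}$ is therefore generated by a finite set $\mathcal D$ of global vector fields, which we may take to be homogeneous. Let $w\ge1$ be such that each of them raises weights by at most $w$. The map $P_U\to P_{U_0}$ is \'etale, so the elements of $\mathcal D$ lift to vector fields that generate the tangent bundle of $P_U$. By the Koecher principle they act on $\bigoplus_kH^0(X_U,\omega^k)$.

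Set $c=n-d$ and let $Y'$ be a component of $Y$. Let $(\mathcal O,\mathfrak m)$ be the local ring of $P_U$ at the generic point of the preimage of $Y'$, and let $u_1,\dots,u_c$ be a regular system of parameters. We can choose $D_1,\dots,D_c\in\mathcal D$ so that the matrix $(D_ju_{j'})$ is invertible over $\mathcal O$. The graded ring of $\mathcal O$ is a polynomial ring over $\mathcal O/\mathfrak m$, and the $D_j$ induce on it a basis of the derivations of degree $-1$. Thus if $F\in\mathfrak m^s\setminus\mathfrak m^{s+1}$, then $D^\beta F=D_1^{\beta_1}\cdots D_c^{\beta_c}F$ is a unit for some $\beta$ with $|\beta|=s$. In order that $F\in\mathfrak m^t$, it is therefore enough that $D^\beta F$ vanish on $Y'$ for all $|\beta|<t$.

Let $F$ have weight $\kappa t$. Each $D^\beta F$ is a section on $X_U$ of weight at most $(\kappa+w)t$. As $t\to\infty$ with $U$ and $Y$ fixed, the number of linear conditions imposed on $F$ by all the components is thus at most
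\[
(1+o(1))\,\frac{t^c}{c!}\cdot\frac{(\kappa+w)^dt^d}{d!}\,\deg Y.
\]
The dimension of $H^0(X_U,\omega^{\kappa t})$ is $(1+o(1))(\kappa t)^n\deg(\Sh_U)/n!$. A nonzero solution therefore exists for large $t$ provided that
\[
\kappa^n>\binom nd(\kappa+w)^d\,\delta(Y).
\]
If $\kappa\ge w$ it suffices that $\kappa^c>4^n\delta(Y)$, and if $\kappa\le w$ it suffices that $\kappa^n>(4w)^n\delta(Y)$. We may take $c_g=4^nw$.
\end{proof}

\begin{corollary}\label{cor_liouville}
Let $Y$ be as in lemma \ref{lem_form}. If $\mu$ vanishes on the closed subschemes of $\Sh_U$ of dimension less than $d$, then
\[
\mu(Y)\le c_g\max\bigl\{\delta(Y)^{1/(n-d)},\,\delta(Y)^{1/n}\bigr\}.
\]
\end{corollary}

\begin{proof}
Take $\kappa,t,F$ as in the lemma. Let $I_Y$ and $I_F$ be the ideals of $Y$ and of the divisor of $F$, and let $J=(I_Y^t:I_F)$. The ideal $J$ contains $I_Y^t$ and is the unit ideal at the generic points of $Y$. It therefore defines a subscheme of dimension less than $d$, and $\mu(J)=0$. Since $JI_F\subseteq I_Y^t$, we get $t\mu(Y)\le\mu(J)+\mu(I_F)\le\kappa t$. Now let $\kappa$ decrease to the stated bound.
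\end{proof}

\subsection{The overlap of two translates}

Let $U\subseteq U_0$ and let $V\subset\Sh_U$ be an integral closed subscheme of dimension $d<n$. For $a\in G(\Af)$ let $V(a)$ be the union of the common irreducible components of the pullbacks of $V$ and $V^a$ to the level $U'=U\cap aUa^{-1}$. This is the $d$-dimensional part of their reduced intersection, so its formation commutes with further pullback.

\begin{lemma}\label{lem_overlap}
We have $\delta(V(a))\to0$ as $\deg(a)\to\infty$.
\end{lemma}

\begin{proof}
Choose $z\in\Sh(\C)$ above the generic point of $V$. The corresponding fibre of $\Sh_{U'}\to\Sh_U$ consists of the points $zu$ with $u\in U/U'$. If $e$ of these lie on $V(a)$, the projection formula gives $\deg V(a)=e\deg V$, so that
\[
\delta(V(a))=\delta(V)\,\frac e{[U:U']}.
\]
If $zu$ lies on $V(a)$, then $zua$ lies on $V$. Hence $e/[U:U']$ is at most $[G(\widehat\Z):U]$ times the measure of the set of $u\in G(\widehat\Z)$ for which $zua$ maps to the image of $V$ in $A_g$. This image is a proper closed subset, and we conclude by theorem \ref{thm_equi}.
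\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm_vanishing}
Suppose that $(y_i)$ has symmetries of arbitrarily large degree. Then $\mu(Y)=0$ for every $U\subseteq U_0$ and every closed subscheme $Y\subset\Sh_U$ of codimension at least two. In particular, $\gamma_W(y_i)/h(y_i)\to0$ for every $W\subset A_g$ of codimension at least two.
\end{theorem}

\begin{proof}
We argue by induction on $d=\dim Y\le n-2$, for all levels at once, starting from the empty subscheme. The ideal of $Y$ contains a product of powers of the ideals of its reduced components. It is therefore enough to treat an integral subscheme $V\subset\Sh_U$ of dimension $d$.

Fix an integer $r$ with $r\delta(V)\ge1$, and a real number $\theta\in(0,1)$. Since $\deg(a^{-1}a')\ge\deg(a')/\deg(a)$, lemma \ref{lem_overlap} allows us to choose successively symmetries $a_1,\dots,a_r$ such that
\[
\delta\bigl(V(a_j^{-1}a_{j'})\bigr)\le\theta\qquad\text{for all }j<j'.
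\]
Pull back the $V^{a_j}$ to a common level contained in $U_0$. We obtain reduced subschemes $V_1,\dots,V_r$ of pure dimension $d$, with ideals $I_1,\dots,I_r$. By \eqref{eq_inv} and lemma \ref{lem_heights}(2),
\begin{equation}\label{eq_incl}
r\mu(V)\le\mu(V_1\cup\dots\cup V_r)+\sum_{j<j'}\mu(I_j+I_{j'}).
\end{equation}

The union is reduced and satisfies $\delta(V_1\cup\dots\cup V_r)\le r\delta(V)$. As $n-d\ge2$, corollary \ref{cor_liouville} and the inductive hypothesis bound the first term on the right by $c_g(r\delta(V))^{1/2}$.

Now fix $j<j'$, and let $T$ be the union of the common components of $V_j$ and $V_{j'}$. It is a pullback of $V(a_j^{-1}a_{j'})^{a_j}$, so $\delta(T)\le\theta$. Because $V_j$ and $V_{j'}$ are reduced, the ideals $I_j+I_{j'}$ and $I_T$ agree at the generic points of $T$. Hence $J=(I_j+I_{j'}:I_T)$ defines a subscheme of dimension less than $d$. From $JI_T\subseteq I_j+I_{j'}$ and corollary \ref{cor_liouville} we deduce
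\[
\mu(I_j+I_{j'})\le\mu(J)+\mu(T)=\mu(T)\le c_g\theta^{1/n}.
\]

Inequality \eqref{eq_incl} now gives $r\mu(V)\le c_g(r\delta(V))^{1/2}+r^2c_g\theta^{1/n}$. Letting first $\theta\to0$ and then $r\to\infty$, we obtain $\mu(V)=0$. The last assertion follows by pulling $W$ back to $\Sh_{U_0}$.
\end{proof}

\subsection{Unipotent symmetries}

The following lemma will supply symmetries in both of our settings.

\begin{lemma}\label{lem_unipotent}
Let $\xi_i\in M_{2g}(\Q_\ell)$ be matrices with bounded eigenvalues and with $\|\xi_i\|\to\infty$. Suppose that there is a neighbourhood $\Omega$ of $0$ in $\Q_\ell$ such that, for all $i$ and all $t\in\Omega$, the matrix $\exp(t\xi_i)$ lies in $G(\Q_\ell)$ and $y_i\exp(t\xi_i)$ is conjugate to $y_i$. Then $(y_i)$ has symmetries of arbitrarily large degree.
\end{lemma}

\begin{proof}
Choose $t_i\in\Q_\ell$ so that $e_i=t_i\xi_i$ has norm 1, and let $e=\lim e_i$. We have $t_i\to0$, so the eigenvalues of $e_i$ tend to zero. Thus $e$ is a nonzero nilpotent matrix.

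Fix $s\in\Q_\ell$. We have $\|e_i^m\|\le\|e_i^{2g}\|^{\lfloor m/2g\rfloor}$ and $e_i^{2g}\to0$, from which $\exp(se_i)\to\exp(se)$. Moreover $st_i\in\Omega$ for most $i$. Hence the unipotent element $\exp(se)$ is a symmetry. Its norm tends to infinity with $|s|$, and by \eqref{eq_deg} so does its degree.
\end{proof}

\section{Isogeny classes}\label{sec_isogeny}

In this section we prove theorems \ref{thm_S} and \ref{thm_density}.

\subsection{The Galois action}

Let $A$ and its polarization be defined over a number field $K$. Choose a symplectic basis of $\prod_\ell T_\ell(A)$. It gives a point $x\in\Sh(\Qb)$ and a representation $\rho:\Gal(\Qb/K)\to G(\widehat\Z)$ such that $\sigma x=x\rho(\sigma)$. Let $\Gamma_\ell$ be the image of the $\ell$-adic component of $\rho$. By theorems of Serre \cite{Ser81,Ser13}, after replacing $K$ by a finite extension we may assume that
\begin{itemize}
\item the Zariski closure of every $\Gamma_\ell$ is connected;
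\item the image of $\rho$ is $\prod_\ell\Gamma_\ell$.
\end{itemize}
Let $R_\ell\subseteq M_{2g}(\Q_\ell)$ be the algebra spanned by $\Gamma_\ell$. By the first property it is spanned by any open subgroup of $\Gamma_\ell$. It is therefore generated, as a unital algebra, by $\operatorname{Lie}\Gamma_\ell$.

Let $\phi:A\to A_y$ be an isogeny of multiplier $N$. Then $y$ lifts to a point $xb$ of $\Sh$, where $b\in G(\Af)$ satisfies $b\Z_\ell^{2g}=\phi^{-1}(T_\ell A_y)$ for all $\ell$. By the second property,
\begin{equation}\label{eq_conj}
xb\cdot(b^{-1}\tau b)\ \text{ is conjugate to }xb\qquad\text{for every }\tau\in\Gamma_\ell .
\end{equation}

Let $y_i=xb_i$ be a sequence as in section \ref{sec_criterion}. We say that it is \textbf{bounded at $\ell$} if the operator norms of the maps $R_\ell\to M_{2g}(\Q_\ell)$, $\beta\mapsto b_i^{-1}\beta b_i$, have a finite limit.

\begin{lemma}\label{lem_unbounded}
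If $(y_i)$ is not bounded at some prime $\ell$, then it has symmetries of arbitrarily large degree.
\end{lemma}

\begin{proof}
The elements $\beta\in R_\ell$ for which $\|b_i^{-1}\beta b_i\|$ has a finite limit form a subalgebra, which is proper by hypothesis. Hence there is $\xi\in\operatorname{Lie}\Gamma_\ell$ such that $\xi_i=b_i^{-1}\xi b_i$ tends to infinity. The eigenvalues of $\xi_i$ are those of $\xi$, and $\exp(t\xi)\in\Gamma_\ell$ for small $t$. By \eqref{eq_conj}, lemma \ref{lem_unipotent} applies.
\end{proof}

To describe the exceptional sets we use the Andr\'e--Pink--Zannier conjecture, proved by Richard and Yafaev.

\begin{theorem}[\cite{RY}]\label{thm_APZ}
The Zariski closure of a subset of a Hecke orbit in $A_g(\Qb)$ is a finite union of weakly special subvarieties.
\end{theorem}

Since $\operatorname{PGSp}_{2g}$ is simple, a proper weakly special subvariety through a Hodge generic point is that point. So every infinite subset of the Hecke orbit of a Hodge generic point is Zariski dense.

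\subsection{The case of an $S$-isogeny class}

\begin{proof}[Proof of theorem \ref{thm_S}]
We first show that, for some $C$, inequality \eqref{eq_main} holds on the $S$-isogeny class outside a proper closed subset of $A_g$. Suppose not. There are only countably many proper closed subsets, so the class contains a generic sequence of points outside $W$ with
\[
\gamma_W(y_i)>\varepsilon h(y_i)+i .
\]
We lift them to points $y_i=xb_i$ with $b_i\in\prod_{\ell\in S}G(\Q_\ell)$. Since $h$ is bounded below, $\gamma_W(y_i)\to\infty$. By lemma \ref{lem_heights} we then have $h(y_i)\to\infty$. Moreover $\lim\gamma_W(y_i)/h(y_i)\ge\varepsilon$. By theorem \ref{thm_vanishing} and lemma \ref{lem_unbounded}, the sequence must be bounded at every prime.

There is thus an $M$ such that, for most $i$, we have $\|b_i^{-1}\beta b_i\|\le M\|\beta\|$ for all $\ell\in S$ and all $\beta\in R_\ell$. For these $i$, every $\tau\in\Gamma_\ell$ with $\|\tau-1\|<1/M$ stabilizes $b_i\Z_\ell^{2g}$. The kernels of the isogenies $A\to A_{y_i}$ are therefore all defined over one finite extension $K'$ of $K$. By the isogeny theorem \cite{Fal,MW}, there are only finitely many abelian varieties $K'$-isogenous to $A$. This contradicts $h(y_i)\to\infty$.

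Finally, let $Z$ be the Zariski closure of the set of points of the class that lie on $W$ or violate \eqref{eq_main}. We have shown that $Z\ne A_g$. The remaining assertions follow from theorem \ref{thm_APZ} and the observation after it.
\end{proof}

\subsection{Almost all multipliers}

\begin{proof}[Proof of theorem \ref{thm_density}]
As $A$ is Hodge generic we have $\operatorname{End}(A)=\Z$. Hence there is an $\ell_0$ such that the $\Gal(\Qb/K)$-module $A[\ell]$ is irreducible for all $\ell>\ell_0$; see \cite[\S3.3]{Lom}, where $\ell_0$ is explicit. For these primes, the only $\Gamma_\ell$-stable lattices in $\Q_\ell^{2g}$ are the multiples of $\Z_\ell^{2g}$.

Suppose that $\mathcal E$ has positive upper density. For fixed $B$, the density of the integers with no prime factor in $[B,B']$ tends to zero as $B'\to\infty$. So for every set of positive upper density there are arbitrarily large primes $\ell$ such that the multiples of $\ell$ in the set still have positive upper density. Iterating, we find primes $\ell_0<\ell_1<\ell_2<\cdots$ and an increasing sequence $N_i\in\mathcal E$ with $\ell_1\cdots\ell_i\mid N_i$.

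Let $\phi_i:A\to A_{y_i}$ be a primitive isogeny of multiplier $N_i$ with $y_i\notin W$ and $\gamma_W(y_i)>\varepsilon\log N_i$, and lift $y_i$ to $xb_i$. Since $\operatorname{End}(A)=\Z$, the variety $A_{y_i}$ determines $\phi_i$ up to sign, so these points of $A_g$ are distinct. They form a generic sequence by theorem \ref{thm_APZ}. As before $h(y_i)\to\infty$. Faltings' isogeny formula gives $h(y_i)\le h(x)+\frac g2\log N_i$, and therefore
\[
\lim_i\gamma_W(y_i)/h(y_i)\ge2\varepsilon/g .
\]
By theorem \ref{thm_vanishing} the symmetries of $(y_i)$ have bounded degree. By lemma \ref{lem_unbounded} the sequence is then bounded at every prime.

Let $\ell=\ell_j$ and $i\ge j$. The prime $\ell$ divides $\deg\phi_i$, and $\phi_i$ does not kill $A[\ell]$. So $b_i\Z_\ell^{2g}$ is not a multiple of $\Z_\ell^{2g}$, and there is $\tau_i\in\Gamma_\ell$ with $a_i=b_i^{-1}\tau_ib_i\notin G(\Z_\ell)$. The determinant of $a_i$ is a unit, so $\|a_i\|\ge\ell$ and $\|a_i^{-1}\|\ge1$. The $a_i$ are bounded for most $i$, so they converge to some $a\in G(\Q_\ell)$. By \eqref{eq_conj} this limit is a symmetry, and by \eqref{eq_deg} it satisfies $\deg(a)\ge\ell_j$. Since $j$ is arbitrary, we have reached a contradiction.
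\end{proof}

\section{Complex multiplication}\label{sec_CM}

For CM points the symmetries come from the reciprocity law.

\begin{lemma}\label{lem_CM}
Let $y\in\Sh(\Qb)$ lie above a point of $\Sigma_\ell$. There is a noncentral cocharacter $\nu$ of $G_{\Q_\ell}$, with weights in $[0,2^g]$, such that $y\nu(t)$ is conjugate to $y$ for all $t\in\Q_\ell^\times$.
\end{lemma}

\begin{proof}
Fix an embedding $\Qb\subset\C$ and write $y=[z,b]$, with $z$ a special point of the Siegel space and $b\in G(\Af)$. Let $T\subset G$ be the Mumford--Tate torus of $z$. Let $\chi$ be its Hodge cocharacter, normalized to have weights 0 and 1. The field of definition $E$ of $\chi$ is the reflex field, and it has degree at most $2^g$. By the reciprocity law for the canonical model \cite{Del}, the point $[z,N_{E/\Q}(\chi(s))b]$ is conjugate to $y$ for every finite id\`ele $s$ of $E$.

Choose a place above $\ell$ at which $A_y$ is not supersingular, and let $\mathfrak l$ be its restriction to $E$. The cocharacter
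\[
\nu_0=\sum_{\iota:E_{\mathfrak l}\to\Qb_\ell}\iota(\chi)
\]
of $T$ is defined over $\Q_\ell$. Its weights lie between $0$ and $[E_{\mathfrak l}:\Q_\ell]$. If $t\in\Q_\ell^\times\subseteq E_{\mathfrak l}^\times$ is viewed as an id\`ele supported at $\mathfrak l$, then $N_{E/\Q}(\chi(t))=\nu_0(t)$.

By the Shimura--Taniyama formula \cite[\S4]{Tat}, the weights of $\nu_0$, divided by $[E_{\mathfrak l}:\Q_\ell]$, are the Newton slopes of the reduction. They are not all equal, so $\nu_0$ is not central. We take $\nu=b_\ell^{-1}\nu_0b_\ell$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm_CM}]
By the Andr\'e--Oort conjecture for $A_g$, proved in \cite{Tsi}, the Zariski closure of a set of CM points is a finite union of special subvarieties. It is therefore enough to prove \eqref{eq_main}, for some $C$, outside a proper closed subset.

If this fails, we obtain as in the proof of theorem \ref{thm_S} a generic sequence $(y_i)$ above $\Sigma_\ell$ with $h(y_i)\to\infty$ and $\lim\gamma_W(y_i)/h(y_i)\ge\varepsilon$. We shall show that it has symmetries of arbitrarily large degree, in contradiction with theorem \ref{thm_vanishing}.

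Let $\nu_i$ be given by lemma \ref{lem_CM}. Passing to a subsequence, we may assume that the $\nu_i$ all have the same set of weights. Write $\nu_i(t)=\sum_mt^mp_{m,i}$, where $p_{m,i}\ne0$ is the projector on the space of weight $m$, and set $\xi_i=\sum_mm\,p_{m,i}$.

Suppose first that $\|\xi_i\|\to\infty$. The eigenvalues of $\xi_i$ are integers, and $\exp(t\xi_i)=\nu_i(\exp t)$ for $t\in\ell^2\Z_\ell$. We conclude by lemma \ref{lem_unipotent}.

Otherwise $\xi_i$ converges. Each $p_{m,i}$ is a polynomial in $\xi_i$ whose coefficients do not depend on $i$, so it converges too. For every integer $k\ge1$, the element $\lim_i\nu_i(\ell^k)$ of $G(\Q_\ell)$ is then a symmetry. Its eigenvalues are the $\ell^{km}$, and there are at least two weights $m$. By \eqref{eq_deg} its degree is at least $\ell^k$.
\end{proof}

\section{Curves of genus three}\label{sec_curves}

\begin{proof}[Proof of corollary \ref{cor_curves}]
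Let $W\subset A_3$ be the closure of the image of $A_1\times A_2$, with its reduced structure. It has dimension 4, hence codimension 2, and it contains no Jacobian of a smooth curve.

Let $\mathcal M$ be the stack over $\Z$ of stable curves of genus 3 of compact type, and let $\mathcal B$ be the divisor of singular curves. It is flat over $\Z$, with reduced generic fibre. The Torelli map $\mathcal M\to\mathcal A_3$ sends this generic fibre into $W$, so $\mathcal B$ is a closed substack of the preimage of $\mathcal W$.

At a place $v$ where $\operatorname{Jac}Y$ has good reduction, the stable model of $Y$ is an $\mathcal O_v$-point of $\mathcal M$. Its intersection number with $\mathcal B$ is $\delta_v$. Thus $\delta_v\le i_v(\operatorname{Jac}Y,W)$, and
\[
\Delta(Y)\le\gamma_W(\operatorname{Jac}Y).
\]
Part (2) now follows from theorem \ref{thm_CM}. Part (1) follows from theorem \ref{thm_S}, because an abelian threefold with endomorphism ring $\Z$ is Hodge generic \cite{Rib}.
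\end{proof}

\end{document}
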